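\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}

\let\Re\relax \DeclareMathOperator{\Re}{Re}
\let\Im\relax \DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\dive}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\est}[1]{\langle #1\rangle}
\newcommand{\bn}[1]{|#1|_{\partial}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{Carleman estimates for moving Zaremba conditions and\\ uniqueness in the dynamic Signorini problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the domains with smooth compact boundary in which the wave equation with Signorini boundary conditions has at most one solution: they are the exteriors of finitely many disjoint convex obstacles. The positive part rests on a Carleman estimate for the Zaremba condition with an arbitrary moving interface. In any other domain, and so in any bounded one, some smooth force produces two smooth solutions that start from rest and satisfy the energy balance. For linear elasticity with frictionless contact, uniqueness fails in this way in every domain.
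\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{General background}

This paper is about waves in a body whose boundary may touch a rigid obstacle but may not cross it. In the scalar case the boundary conditions, named after Signorini, read
$$u\ge0,\qquad \p_\nu u\ge 0,\qquad u\,\p_\nu u=0 .$$
Each boundary point carries a Dirichlet or a Neumann condition, as in the Zaremba problem. However, the interface between the two regions moves and is one of the unknowns. The question is whether the data determine the motion.

The static problem is governed by a convex functional and is well understood (see \cite{DL}). Much less is known in dynamics. Lebeau and Schatzman \cite{LS} proved existence, uniqueness and conservation of energy for the scalar wave equation in a half-space, using the positivity of an explicit Fourier multiplier on the boundary. Kim \cite{Kim} obtained existence in smooth bounded domains. For the system of elasticity, the existence results require viscosity or a relaxed contact law (see \cite{EJK}, and the discussion in \cite{DEP}). To our knowledge, uniqueness has remained open both for the scalar equation with a curved boundary and for elastic bodies of dimension at least two. For systems with finitely many degrees of freedom, a smooth force can produce two motions through an accumulation of impacts (see \cite{Sch,Bal}). Continuous models do not inherit these examples, since the theorem of \cite{LS} covers the elastic bar.

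We settle both uniqueness questions. One step of our uniqueness argument parallels the proof by Cornilleau and Robbiano \cite{CR} of a Carleman estimate for the elliptic Zaremba problem. They eliminate the interior and obtain one equation on the boundary, which links two unknown traces carried by complementary sets. A factorization of the boundary symbol turns these traces into orthogonal functions. The equation makes them almost proportional, so both are small.

No such factorization is available for an unknown interface, but the orthogonality survives as an inequality: the two traces of a difference of Signorini solutions have a non-positive product. Everything then depends on the sign of the boundary operator in a weighted space. We show that it is positive outside a convex obstacle. In all other cases it reverses the sign of some function, and this produces two solutions.

\subsection{The dynamic Signorini problem}

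Let $n\ge2$ and let $\Omega\subset\R^n$ be a connected open set, lying on one side of its boundary. We assume that $\p\Omega$ is non-empty, compact and smooth, and we denote by $\nu$ the outward normal. Let $t_f>0$ and $\Box=\p_t^2-\Delta$. The scalar problem is
\begin{equation}\label{S}
\left\{\begin{array}{ll}
\Box u=f&\text{in }(0,t_f)\times\Omega,\\
u\ge0,\quad \p_\nu u\ge0,\quad u\,\p_\nu u=0&\text{on }(0,t_f)\times\p\Omega,\\
(u,\p_tu)_{|t=0}=(u_0,u_1)&\text{in }\Omega,
\end{array}\right.
\end{equation}
with $f\in L^2$ and $(u_0,u_1)\in H^1(\Omega)\times L^2(\Omega)$. If $u\in H^1$ and $\Box u\in L^2$, the normal derivative is defined by Green's formula
\begin{equation}\label{green}
\est{\p_\nu u,\psi}=\iint\big(\nabla u\cdot\nabla\psi-\p_tu\,\p_t\psi-\psi\,\Box u\big)\,dx\,dt
\end{equation}
for $\psi\in H^1$ vanishing near the ends of the time interval. Let $\mathcal C$ be the set of functions in $L^\infty(0,t_f;H^1(\Omega))\cap W^{1,\infty}(0,t_f;L^2(\Omega))$ with non-negative trace. A \emph{finite-energy solution} of \eqref{S} is a function $u\in\mathcal C$ that satisfies the equation, the initial conditions and
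\begin{equation}\label{VI}
\est{\p_\nu u,\phi(\tilde u-u)}\ge0\qquad\text{for all }\tilde u\in\mathcal C\text{ and }0\le\phi\in C_c^\infty((0,t_f)\times\R^n).
\end{equation}
By a \emph{smooth solution} we mean a classical solution in $C_c^\infty([0,t_f]\times\overline\Omega)$. It is a finite-energy solution.

\begin{theorem}\label{T1}
\begin{enumerate}
\item[(i)] If $\R^n\setminus\Omega$ is a finite disjoint union of compact convex sets, then \eqref{S} has at most one finite-energy solution for each choice of the data.
\item[(ii)] Otherwise, and in particular if $\Omega$ is bounded, there is $f\in C_c^\infty([0,t_f]\times\overline\Omega)$ such that \eqref{S}, with $u_0=u_1=0$, has two distinct smooth solutions.
\end{enumerate}
\end{theorem}

We turn to elasticity. For a displacement $u$ with values in $\R^n$, set $e(u)=\frac12(\nabla u+\nabla u^{\top})$ and $\Sigma(u)=\lambda(\dive u)I+2\mu\,e(u)$, where $\mu>0$ and $n\lambda+2\mu>0$. Frictionless contact is described by
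\begin{equation}\label{E}
\left\{\begin{array}{ll}
\p_t^2u-\dive\Sigma(u)=f&\text{in }(0,t_f)\times\Omega,\\
\Sigma(u)\nu=-p\,\nu,\quad p\ge0,\quad u\cdot\nu\le0,\quad p\,u\cdot\nu=0&\text{on }(0,t_f)\times\p\Omega,\\
(u,\p_tu)_{|t=0}=(u_0,u_1)&\text{in }\Omega.
\end{array}\right.
\end{equation}

\begin{theorem}\label{T2}
For every $\Omega$, $\lambda$, $\mu$ and $t_f$ as above, there is $f\in C_c^\infty([0,t_f]\times\overline\Omega;\R^n)$ such that \eqref{E}, with $u_0=u_1=0$, has two distinct smooth solutions.
\end{theorem}

We call \emph{gap} and \emph{pressure} the boundary functions $(v,p)=(u,\p_\nu u)$ in the scalar case and $(v,p)=(-u\cdot\nu,p)$ in the elastic case. For a smooth solution, $p\,\p_tv=0$ everywhere. Hence the variation of the energy is exactly the work of $f$. Neither regularity nor the energy balance can therefore restore uniqueness.

Both counterexamples come from the following criterion. It is an analogue of the sign-reversal criterion for linear complementarity problems (see \cite{CPS}).

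\begin{proposition}\label{crit}
Let $w\in C_c^\infty((-\infty,t_f]\times\overline\Omega)$ vanish for $t\le0$ and solve the interior equation of \eqref{S} or \eqref{E} with $f=0$. In the elastic case, assume that $\Sigma(w)\nu$ is normal to $\p\Omega$. Let $(g,h)$ be the gap and the pressure of $w$, in either order. Assume that $g\ge0$ and that there is $\chi\in C^\infty((0,t_f]\times\p\Omega;[0,1])$ such that
$$\chi=1\ \text{ where }g>0,\qquad \chi h\le0,\qquad |\p^\alpha\chi|\le C_\alpha t^{-N_\alpha}\ \text{ for all }\alpha.$$
Then, for some smooth compactly supported $f$ and zero initial data, the problem has two smooth solutions whose difference is $w$.
\end{proposition}

We build $w$ from whispering gallery modes for Theorem \ref{T1}, and from a load moving faster than Rayleigh waves for Theorem \ref{T2}. In both cases $w$ emerges from zero through a sequence of scales, in the spirit of classical counterexamples such as \cite{CJS}.

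\subsection{Carleman estimate for moving Zaremba conditions}

\subsubsection{Notations}
We write $\|\cdot\|$ for the $L^2$ norm on $\Omega$ or $\R\times\Omega$, and $\bn{\cdot}$ for the $L^2$ norm on the corresponding boundary. We set $\est{X}=(1+|X|^2)^{1/2}$. The Laplace variable dual to time is $\sigma$, and $\gamma=\Re\sigma$. Functions of $(t,x)$ are real, and duality brackets between complex functions are sesquilinear.

\subsubsection{Carleman estimate}

\begin{theorem}\label{T3}
Let $\Omega$ be the complement of a smooth compact convex set. There are $c,C,\gamma_0>0$ such that, if $\gamma\ge\gamma_0$, $e^{-\gamma t}w\in H^1(\R\times\Omega)$ and $e^{-\gamma t}\Box w\in L^2(\R\times\Omega)$, then
$$c\gamma^2\|e^{-\gamma t}w\|^2+c\gamma\,\bn{e^{-\gamma t}w}^2\le C\gamma^{-2}\|e^{-\gamma t}\Box w\|^2+\est{\p_\nu w,e^{-2\gamma t}w}.$$
\end{theorem}

\begin{remark}
The last term is defined by \eqref{green}. It vanishes if $w$ satisfies a Dirichlet condition on some part of $\R\times\p\Omega$ and a Neumann condition on the rest. The constants do not depend on the interface. The curvature of the obstacle may vanish.
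\end{remark}

Section 2 contains the proof of Theorem \ref{T3}. In Section 3 we prove Proposition \ref{crit} and Theorem \ref{T1}, and in Section 4 Theorem \ref{T2}. Section 5 gathers some comments. Two technical lemmas are proved in the appendices.

\section{Proof of Theorem \ref{T3}}

Let $\gamma=\Re\sigma\ge1$. For $v\in H^1(\Omega)$ we set $N(v)^2=\|\nabla v\|^2+|\sigma|^2\|v\|^2$.

\subsection{Reduction to the boundary}

For $F\in L^2(\Omega)$, let $\mathcal G_\sigma F\in H^1_0(\Omega)$ be the solution of $(\sigma^2-\Delta)v=F$. For $g\in H^{1/2}(\p\Omega)$, let $\mathcal P_\sigma g\in H^1(\Omega)$ be the solution of $(\sigma^2-\Delta)v=0$ with trace $g$. They exist because the associated form, multiplied by $\bar\sigma$, has real part $\gamma N(v)^2$. We set $\Lambda_\sigma g=\p_\nu\mathcal P_\sigma g$. If $v\in H^1(\Omega)$ has trace $g$ and $(\sigma^2-\Delta)v=F$, then
\begin{equation}\label{bdry}
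v=\mathcal P_\sigma g+\mathcal G_\sigma F,\qquad \p_\nu v=\Lambda_\sigma g+\p_\nu\mathcal G_\sigma F .
\end{equation}
The second relation is the equation between the two traces. We shall use the classical bounds
\begin{equation}\label{dir}
\|\mathcal G_\sigma F\|\le\gamma^{-2}\|F\|,\qquad \bn{\p_\nu\mathcal G_\sigma F}\le C\gamma^{-1/2}\|F\|,\qquad \|\mathcal P_\sigma g\|\le C\gamma^{-1/2}\bn{g}.
\end{equation}
Indeed, $v=\mathcal G_\sigma F$ satisfies $\gamma N(v)^2\le\|F\|\,|\sigma|\,\|v\|$. Thus $N(v)\le\gamma^{-1}\|F\|$, which gives the first bound. Next, multiply the equation by $\tilde\nu\cdot\nabla\bar v$, where $\tilde\nu$ is a compactly supported extension of $\nu$, and integrate by parts. As $|\Im\sigma^2|\le2\gamma|\sigma|$, we get $\bn{\p_\nu v}^2\le C(\|F\|N(v)+\gamma N(v)^2)$, which gives the second bound. The third is dual to the second, since $\est{\mathcal P_\sigma g,F}=-\est{g,\p_\nu\mathcal G_{\bar\sigma}F}$.

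\subsection{Positivity of the boundary operator}

\begin{proposition}\label{pos}
There are $c,\gamma_0>0$ such that $\Re\est{\Lambda_\sigma g,g}\ge c\gamma\bn{g}^2$ for all $g\in H^{1/2}(\p\Omega)$ and $\gamma\ge\gamma_0$.
\end{proposition}

In a half-space, $\Lambda_\sigma$ has symbol $(\sigma^2+|\xi|^2)^{1/2}$, and this is the observation used in \cite{LS}. In general we rotate the normal variable into the complex plane, a technique due to Aguilar and Combes \cite{AC} and used for convex obstacles by Sj\"ostrand and Zworski \cite{SZ}. The point here is to rotate by exactly $-\arg\sigma$.

\begin{proof}
Let $d$ be the distance to the obstacle, which is smooth on $\overline\Omega$. One has $\nabla^2d=\mathcal W(I+d\,\mathcal W)^{-1}$, where $\mathcal W\ge0$ is the Weingarten map at the nearest boundary point, extended by $0$ in the normal direction. Hence $0\le d\,\nabla^2d\le I$, and $\nabla^2d$, $\nabla^3d$ are bounded. Choose $\psi$ with $\psi(0)=\psi'(0)=0$ such that $\psi''$ is smooth, compactly supported, valued in $[0,1]$ and equal to $1$ near $0$. The Hessian of $\psi(d)$ is
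$$H=\psi''(d)\,\nabla d\otimes\nabla d+\psi'(d)\,\nabla^2d .$$
It satisfies $0\le H\le I$, its gradient is bounded, and $H=\nu\otimes\nu$ on $\p\Omega$. For complex $\varrho$, set $M=I+(\varrho-1)H$, $J=\det M$ and
$$a_\varrho(v,\phi)=\int_\Omega\big(M^{-2}\nabla v\cdot\nabla\bar\phi+\sigma^2v\bar\phi\big)J\,dx .$$

Write $\sigma=|\sigma|e^{i\vartheta}$ with $|\vartheta|<\pi/2$, and let $\varrho$ lie on the short arc of the unit circle from $1$ to $e^{-i\vartheta}$. The matrix $M$ is diagonal in a real orthonormal basis, with eigenvalues $m$ on the segment $[1,\varrho]$. So $2^{-1/2}\le|m|\le1$ and $\arg m$ lies between $0$ and $-\vartheta$. It follows that $|\arg(e^{-i\vartheta}m^{-2})|\le|\vartheta|$ and
$$\Re(e^{-i\vartheta}m^{-2})\ge\cos\vartheta=\gamma/|\sigma| .$$
Moreover $\Re(e^{-i\vartheta}\sigma^2)=\gamma|\sigma|$, and $\nabla J/J$ is bounded uniformly in $\varrho$ and $\sigma$. For $v\in H^1(\Omega)$ and $\gamma$ large, we obtain
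\begin{equation}\label{coer}
\Re\big(e^{-i\vartheta}a_\varrho(v,v/\bar J)\big)\ge\frac{\gamma}{|\sigma|}N(v)^2-C\|v\|\,\|\nabla v\|\ge\frac{\gamma}{2|\sigma|}N(v)^2 .
\end{equation}

Multiplication by $1/\bar J$ is an automorphism of $H^1_0(\Omega)$. By the Lax--Milgram lemma, there is a unique $v_\varrho\in H^1(\Omega)$ with trace $g$ such that $a_\varrho(v_\varrho,\cdot)=0$ on $H^1_0(\Omega)$. By perturbation this remains true in a connected complex neighborhood of the arc, and $v_\varrho$ is holomorphic in $\varrho$ there.

For real $\varrho>0$, the map $x\mapsto x+(\varrho-1)\psi'(d)\nabla d$ is a diffeomorphism of $\overline\Omega$, since it acts on each normal half-line by an increasing bijection. It fixes $\p\Omega$ pointwise and has Jacobian matrix $M$, so it transforms $a_1$ into $a_\varrho$. Therefore, for each fixed $\phi\in H^1(\Omega)$,
$$a_\varrho(v_\varrho,\phi)=\est{\Lambda_\sigma g,\phi_{|\p\Omega}}$$
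for real $\varrho$ near $1$. By analytic continuation this holds on the whole arc.

Take $\varrho=e^{-i\vartheta}$ and $\phi=v_\varrho/\bar J$. As $J=\varrho$ on $\p\Omega$, we find $\est{\Lambda_\sigma g,g}=e^{-i\vartheta}a_\varrho(v_\varrho,v_\varrho/\bar J)$. We conclude by \eqref{coer} and the trace inequality $|\sigma|\bn{g}^2\le CN(v_\varrho)^2$.
\end{proof}

\subsection{End of the proof}

Let $v$ and $F$ be the Laplace transforms in time of $w$ and $\Box w$ on the line $\Re\sigma=\gamma$, and let $g$ be the trace of $v$. By \eqref{green} and Plancherel's formula,
$$\est{\p_\nu w,e^{-2\gamma t}w}=\frac1{2\pi}\int\Re\est{\p_\nu v,g}\,d\Im\sigma .$$
For almost every $\sigma$, Proposition \ref{pos}, \eqref{bdry} and \eqref{dir} give
$$\Re\est{\p_\nu v,g}\ge\frac c2\gamma\bn{g}^2-C\gamma^{-2}\|F\|^2,\qquad \gamma^2\|v\|^2\le C\gamma\bn{g}^2+C\gamma^{-2}\|F\|^2 .$$
Integrating in $\Im\sigma$ proves Theorem \ref{T3}.\qed

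\section{Proof of Theorem \ref{T1}}

\subsection{Uniqueness outside convex obstacles}

Let $w$ be the difference of two finite-energy solutions, extended by zero for $t<0$. It belongs to $H^1$ and solves $\Box w=0$ in $(-\infty,t_f)\times\Omega$. Adding the two inequalities \eqref{VI}, we get
\begin{equation}\label{sign}
\est{\p_\nu w,\phi w}\le0\qquad\text{for }0\le\phi\in C_c^\infty((0,t_f)\times\R^n).
\end{equation}
Since $w/t\in L^2$ by Hardy's inequality, cutting $w$ off near $t=0$ approximates it in $H^1$. So \eqref{sign} extends to $0\le\phi\in C_c^\infty((-\infty,t_f)\times\R^n)$.

Suppose that $w\ne0$, and let $t_0<t_f$ be the largest time before which $w$ vanishes. Take $\eps>0$ such that $t_0+2\eps<t_f$ and the obstacles are more than $5\eps$ apart. By finite speed of propagation, for $t\le t_0+2\eps$, the function $w$ vanishes at distance greater than $2\eps$ from $\p\Omega$.

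Fix one obstacle and let $\phi=\phi_1(t)\phi_2(x)$ be a cut-off function as follows. The factor $\phi_1$ equals $1$ on $[t_0-1,t_0+\eps]$ and is supported in $\{t<t_0+2\eps\}$. The factor $\phi_2$ equals $1$ within distance $2\eps$ of the obstacle and vanishes beyond distance $3\eps$. Then $\phi w$, extended by zero, is an $H^1$ function on the exterior of this obstacle, and $\Box(\phi w)$ is in $L^2$ and supported in $\{t\ge t_0+\eps\}$. By \eqref{sign},
$$\est{\p_\nu(\phi w),e^{-2\gamma t}\phi w}=\est{\p_\nu w,\phi^2e^{-2\gamma t}w}\le0 .$$
Theorem \ref{T3} gives $\|e^{-\gamma t}\phi w\|\le Ce^{-\gamma(t_0+\eps)}$ for all large $\gamma$. Thus $\phi w=0$ for $t\le t_0+\eps$. This holds for each obstacle and contradicts the choice of $t_0$, which proves (i).\qed

\subsection{Proof of Proposition \ref{crit}}

We first bound $|h|$ by a smooth function that is flat at $t=0$. Let $h^*(r)$ be the supremum of $|h|$ for $t\le\min(r,t_f)$. Choose $0\le\phi\in C_c^\infty(1,2)$ with integral $1$, and set $M(t)=t^{-1}\int\phi(r/t)h^*(r)\,dr$ for $t>0$. Then $M\ge h^*$, and all derivatives of $M$ vanish to infinite order at $t=0$, because $h^*$ does. Let $0\le\psi\in C_c^\infty(\R^n)$ equal $1$ on the spatial projection of $\supp w$, and put
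$$m=-\chi h+(1-\chi)\psi M\quad\text{for }t>0,\qquad m=0\quad\text{for }t\le0 .$$
The derivatives of $\chi$ grow at most polynomially, so $m$ is smooth. Moreover,
$$m\ge0,\qquad m+h=(1-\chi)(\psi M+h)\ge0,\qquad g\,(m+h)=0 .$$

Choose a smooth compactly supported $u$, vanishing for $t\le0$, whose gap and pressure are $(0,m)$, listed in the same order as $(g,h)$. In the elastic case we also require the traction to be normal. This amounts to prescribing $u$ and $\p_\nu u$ on the boundary, because the matrix $\mu I+(\lambda+\mu)\nu\otimes\nu$ is invertible. Define $f$ by the interior equation for $u$. Then $u$ is a solution. So is $u+w$, whose boundary data are $(g,m+h)$.\qed

\subsection{A model near a gliding ray}

We now assume that $\R^n\setminus\Omega$ is not as in (i). Then some unit speed geodesic $x^0(s)$ of $\p\Omega$ has curvature
$$\kappa(s)=-\nu\cdot\p_s^2x^0(s)$$
positive at $s=0$. If $\Omega$ is bounded, take a boundary point farthest from the origin. If not, $\R^n\setminus\Omega$ is compact with finitely many components. Without such a geodesic each component would be locally convex, hence convex by Tietze's theorem. After a dilation of space and time, we may assume $\kappa(0)=1/2$.

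Near $x^0(0)$ we use coordinates $(s,z,y)\in\R\times\R^{n-2}\times[0,\infty)$. Here $y$ is the distance to $\p\Omega$, and $(s,z)$ are the Fermi coordinates along the geodesic of the nearest boundary point. Then
\begin{equation}\label{lap}
\Delta=\p_y^2+\big(1+2\kappa(s)y+O(y^2+|z|^2)\big)\p_s^2+\Delta_z+O(y+|z|)\,\p_z\p_{(s,z)}+\text{first-order terms},
\end{equation}
with smooth coefficients. Given small numbers $t_j,\rho_j$ and $\theta_j>0$, define rescaled variables by
\begin{equation}\label{scale}
t=t_j+\theta_jT,\qquad t-s=\rho_j+\theta_j^3U,\qquad z=\theta_j^2Z,\qquad y=\theta_j^2Y ,
\end{equation}
and write $X=(T,U,Z)\in\R^n$. As these numbers tend to $0$, the operator $L_j=\theta_j^4\Box$ tends to
$$L_\infty=2\p_T\p_U-Y\p_U^2-\p_Y^2-\Delta_Z .$$
This is a form of Friedlander's model \cite{Fr}; see \cite{Iv} for another use of its gallery modes in counterexamples.

For $\gamma>0$ and real $\xi\neq0$, $\zeta$, the function $e^{\sigma T+i\xi U+i\zeta\cdot Z}W(Y)$ solves $L_\infty=0$ if and only if
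\begin{equation}\label{ode}
W''=(\xi^2Y+\omega)W,\qquad\omega=2i\xi\sigma+|\zeta|^2 .
\end{equation}
The solutions in $L^2(0,\infty)$ are the multiples of $\Ai(|\xi|^{2/3}Y+\omega|\xi|^{-4/3})$. For them, $-W'(0)=\Lambda W(0)$ with
$$\Lambda(\sigma,\xi,\zeta)=-|\xi|^{2/3}\,\frac{\Ai'}{\Ai}\big(\omega|\xi|^{-4/3}\big).$$
By Lemma \ref{airy},
\begin{equation}\label{Lbound}
|\Lambda|\le\frac{|\xi|}{2\gamma}+4|\omega|^{1/2}.
\end{equation}
For $G\in C_c^\infty(\R^n)$, we define $\Lambda G$ by multiplying the Fourier--Laplace transform of $G$ by this symbol. By Cauchy's theorem the result does not depend on $\gamma>0$. It is smooth and bounded by $C_\gamma e^{\gamma T}$ for each $\gamma>0$, and it vanishes at times preceding the support of $G$.

\begin{proposition}\label{model}
There are $q>1$, a vector $P=(T_0,U_0,0)$ with $T_0>0$, and a non-zero function $0\le G\in C_c^\infty(\R^n)$ supported in $\{0\le T\le T_0/2\}$, such that
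\begin{equation}\label{neg}
\sum_{m\ge0}q^{-m}(\Lambda G)(X+mP)<0\qquad\text{for all }X\in\supp G.
\end{equation}
\end{proposition}

The idea is as follows. A train of narrow bumps, tuned to a gallery mode, excites this mode a quarter of a period out of phase. The response is thus small on the bumps themselves, and a much weaker earlier train can dictate its sign there.

\begin{proof}
\emph{Step 1: response to a wave train.} Let $-a$ be a zero of $\Ai$ and let $B\in C_c^\infty(\R\times\R^{n-1})$ be real. Let $\Gamma(\Phi)=\sum_\ell\Gamma_\ell e^{i\ell\Phi}$ be smooth, real, even and $2\pi$-periodic, with $\Gamma_1=1$. For $\delta\in(0,1)$ set
$$G=B(\tau,V)\,\Gamma(\Phi),\qquad\tau=\delta^2T,\qquad V=\Big(\frac{\delta}{\sqrt a}\big(U+\tfrac a6T\big),\ \delta Z\Big),\qquad\Phi=U+\tfrac a2T .$$
For $\eta=(\eta_1,\eta')\in\R\times\R^{n-2}$ let $Q(\eta)=\frac12(|\eta'|^2-\eta_1^2/9)$. With $D=-i\nabla_V$, define
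$$A(\tau,\cdot)=\int_{-\infty}^\tau e^{i(\tau-\tau')Q(D)}B(\tau',\cdot)\,d\tau' .$$
Suppose that $-a\ell^{2/3}$ is not a zero of $\Ai$ for $2\le\ell\le L$. We claim that
\begin{equation}\label{train}
\limsup_{\delta\to0}\ \sup_X\ e^{-\tau}\big|\delta^2\Lambda G+\Im\big(e^{i\Phi}A(\tau,V)\big)\big|\le C_B\sum_{|\ell|>L}|\ell\,\Gamma_\ell|,
\end{equation}
where $C_B$ depends only on $B$.

Decompose $B$ into exponentials $e^{\varsigma\tau+i\eta\cdot V}$ with $\Re\varsigma=1$. Then
$$\delta^2\Lambda G=(2\pi)^{-n}\sum_\ell\Gamma_\ell e^{i\ell\Phi}\int e^{\varsigma\tau+i\eta\cdot V}\,\delta^2\Lambda(\sigma,\xi,\zeta)\,\hat B(\varsigma,\eta)\,d\Im\varsigma\,d\eta,$$
where
$$\xi=\ell+\frac{\delta\eta_1}{\sqrt a},\qquad\zeta=\delta\eta',\qquad\sigma=\frac{i\ell a}2+\frac{i\delta\eta_1\sqrt a}6+\delta^2\varsigma .$$
Here $\gamma=\delta^2$, so \eqref{Lbound} gives
$$\delta^2|\Lambda|\le\tfrac12|\ell|+C_a\,\delta\,\est{\ell}\,(1+|\varsigma|+|\eta|).$$
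This bound allows dominated convergence. It shows that the terms $|\ell|>L$ contribute at most the right-hand side of \eqref{train}, and that the term $\ell=0$ tends to $0$. For $\ell\ne0$, the argument $\omega|\xi|^{-4/3}$ tends to $-a|\ell|^{2/3}$. Thus $\delta^2\Lambda\to0$ if $2\le|\ell|\le L$. For $\ell=1$, Taylor's formula gives
$$\omega+a\xi^{4/3}=\xi\big(2i\sigma+a\xi^{1/3}\big)+|\zeta|^2=2i\delta^2\big(\varsigma-iQ(\eta)\big)+O(\delta^3).$$
As $\Ai'/\Ai$ has a simple pole with residue $1$ at $-a$, we get $\delta^2\Lambda\to\frac i2(\varsigma-iQ(\eta))^{-1}$. The corresponding term is $\frac i2e^{i\Phi}A$, and the term $\ell=-1$ is its conjugate. This proves \eqref{train}.

\medskip
\emph{Step 2: choice of the parameters.} Fix a non-zero $0\le b\in C_c^\infty(\R^{n-1})$ supported in the unit ball. The form $Q$ is non-degenerate. By the explicit kernel of $e^{i\tau Q(D)}$, the function $\tau^{(n-1)/2}e^{i\tau Q(D)}b$ tends to a non-zero constant as $\tau\to\infty$, uniformly on the unit ball. Hence there are $\tau_0\ge1$, $\varphi\in\R$ and $c_0>0$ such that
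$$\Im\big(e^{i\varphi}e^{i\tau_0Q(D)}b\big)\ge4c_0\qquad\text{for }|V|\le1 .$$
Let $C_0$ bound $|e^{i\tau Q(D)}b|$ for all $\tau$ and $V$. Fix $q\ge\max(2e^{\tau_0},2C_0/c_0)$.

For $\eps\in(0,1/2)$, take $B=\beta(\tau)b(V)$, where $\beta\ge0$ is supported in $[0,\eps]$ and has integral $1$. Take $\Gamma\ge0$ supported in $[-\eps,\eps]+2\pi\mathbb Z$. Set
$$T_0=\tau_0\delta^{-2},\qquad U_0=-aT_0/6 .$$
Translation by $P$ adds $\tau_0$ to $\tau$, fixes $V$, and adds $aT_0/3$ to $\Phi$. We only consider those $\delta$ for which $aT_0/3\equiv\varphi$ modulo $2\pi$. They form a sequence tending to $0$.

For $X\in\supp G$, let $I_m=\Im\big(e^{i(\Phi+m\varphi)}A(\tau+m\tau_0,V)\big)$. At such a point, $0\le\tau\le\eps$, $|V|\le1$ and $|e^{i\Phi}-1|\le\eps$. With constants depending only on $b$,
$$A(\tau,V)=b(V)\int_0^\tau\beta+O(\eps),\qquad A(\tau+\tau_0,V)=e^{i\tau_0Q(D)}b\,(V)+O(\eps).$$
Therefore $|I_0|\le C\eps$ and $I_1\ge4c_0-C\eps$, while $|I_m|\le C_0$ for all $m$. We fix $\eps$ so small that
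$$\sum_{m\ge0}q^{-m}I_m\ge\frac{4c_0}q-2C\eps-\frac{2C_0}{q^2}\ge\frac{2c_0}q .$$
This fixes $B$ and $\Gamma$.

Next, choose $L$ so large that the right-hand side of \eqref{train} is less than $c_0/(6q)$. Then choose $a$ satisfying the hypothesis of Step 1, which is possible by Lemma \ref{airy}. On $\supp G$ we have $\sum_mq^{-m}e^{\tau+m\tau_0}\le2e<6$. For small $\delta$, \eqref{train} therefore gives
$$\delta^2\sum_{m\ge0}q^{-m}(\Lambda G)(X+mP)\le-\frac{c_0}q\qquad\text{on }\supp G .$$
Finally, $G\neq0$ for small $\delta$, and $G$ is supported in $\{0\le T\le T_0/2\}$.
\end{proof}

\subsection{End of the proof}

With $G$, $P$ and $q$ as in Proposition \ref{model}, we take in \eqref{scale}
$$\theta_j=j^{-2},\qquad t_j=T_0\sum_{i>j}\theta_i,\qquad\rho_j=U_0\sum_{i>j}\theta_i^3 .$$
For large $j$, let $g_j$ be the function on $\R\times\p\Omega$ equal to $G$ in the $j$-th rescaled variables. Let $w_j$ be the smooth solution of
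$$\Box w_j=0,\qquad w_j=g_j\ \text{ on }\R\times\p\Omega,\qquad w_j=0\ \text{ for }t\le t_j .$$
The standard estimates for the Dirichlet problem give, for every $k$,
\begin{equation}\label{crude}
\|w_j\|_{C^k(\{t\le1\})}\le C_k\,j^{N_k}.
\end{equation}
Let $W_j(X,Y)$ be $w_j$ written in the $j$-th rescaled variables, and $h_j(X)=-\p_YW_j(X,0)$. The next lemma is proved in Appendix B.

\begin{lemma}\label{resc}
There are $C,N$ such that $|h_j(X)|\le C\est{X}^N$ for $|X|\le(\log j)^2$ and $j$ large. Moreover, $h_j\to\Lambda G$ uniformly on compact sets.
\end{lemma}

For a large integer $j_0$, set
$$w=\sum_{j\ge j_0}q^{-j}w_j .$$
By \eqref{crude}, $w$ is smooth for $t\le1$. It solves the wave equation and vanishes for $t\le0$. Its trace $g=\sum q^{-j}g_j$ is non-negative, and does not vanish identically on any time interval $(0,\eps)$.

The series in \eqref{neg} is continuous. It is therefore negative on a compact neighborhood $\mathcal K$ of $\supp G$, which we take inside $\{-T_0/8\le T\le5T_0/8\}$. Consider a boundary point whose $j$-th coordinates are $X\in\mathcal K$, and let $X_{j,m}$ be its $(j+m)$-th coordinates. From the definitions, $X_{j,m}\to X+mP$ as $j\to\infty$ for each $m$, and $|X_{j,m}|\le C(1+m)$ for $m\le j$, uniformly on $\mathcal K$. Since $t_{j-1}=t_j+T_0\theta_j$, the functions $w_i$ with $i<j$ still vanish near this point. Hence, at this point,
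$$q^j\theta_j^2\,\p_\nu w=\sum_{m\ge0}q^{-m}\Big(\frac{\theta_j}{\theta_{j+m}}\Big)^2h_{j+m}(X_{j,m}).$$
By \eqref{crude}, the terms with $m>(\log j)^{3/2}$ have a sum bounded by
$$C\sum_{m>(\log j)^{3/2}}q^{-m}(j+m)^{N'}$$
for some $N'$, and this tends to $0$. By Lemma \ref{resc}, the other terms are bounded by $Cq^{-m}(1+m)^N$, and each converges to $q^{-m}\Lambda G(X+mP)$. So the sum converges to the series in \eqref{neg}, uniformly on $\mathcal K$. If $j_0$ is large, $\p_\nu w<0$ on the $j$-th copy of $\mathcal K$ for all $j\ge j_0$. These copies are disjoint.

Let $\chi_0\in C_c^\infty(\R^n;[0,1])$ be supported in $\mathcal K$ and equal to $1$ on $\supp G$, and let $\chi$ be the sum of its rescaled copies for $j\ge j_0$. As $t_j\sim T_0/j$, we have $|\p^\alpha\chi|\le C_\alpha t^{-6|\alpha|}$. Proposition \ref{crit}, with $h=\p_\nu w$, gives two distinct smooth solutions on any short interval $[0,\eps]$. For a given $t_f$, we translate them by $t_f-\eps$ and extend them by zero to earlier times. This proves (ii).\qed

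\section{Proof of Theorem \ref{T2}}

After rescaling time, we may assume $\mu=1$. We set $\varkappa=(\lambda+2)^{-1}\in(0,1)$.

\subsection{A moving load on a half-space}

Consider the half-space $\{Y>0\}$, with time $T$, and solutions depending only on $T$, $Y$ and one tangential variable $X_1$. For $\gamma=\Re\sigma>0$ and $k\in\R$, set
$$\alpha_P=(k^2+\varkappa\sigma^2)^{1/2},\qquad\alpha_S=(k^2+\sigma^2)^{1/2},\qquad\mathcal D(\sigma,k)=(2k^2+\sigma^2)^2-4k^2\alpha_P\alpha_S,$$
where the roots have positive real part. Take
$$\phi=Ae^{\sigma T+ikX_1-\alpha_PY},\qquad\psi=Be^{\sigma T+ikX_1-\alpha_SY}.$$
The displacement whose $X_1$ and $Y$ components are $(\p_1\phi+\p_Y\psi,\ \p_Y\phi-\p_1\psi)$ solves the elastic system. Its traction is normal, with pressure $e^{\sigma T+ikX_1}$, exactly when
$$-2ik\alpha_PA+(2k^2+\sigma^2)B=0,\qquad(2k^2+\sigma^2)A+2ik\alpha_SB=-1 .$$
The determinant is $\mathcal D$. It is non-zero: otherwise there would be a non-zero decaying traction-free mode, and the energy identity would force $\sigma^2\le0$. Solving the system, we find the gap $\mathcal R(\sigma,k)e^{\sigma T+ikX_1}$, where
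$$\mathcal R(\sigma,k)=\frac{\sigma^2\alpha_P}{\mathcal D(\sigma,k)} .$$

Fix $c\in(0,1)$ so close to $1$ that
$$\mathcal D_0:=(2-c^2)^2-4\sqrt{1-c^2}\sqrt{1-\varkappa c^2}>0 .$$
This means that $c$ lies between the Rayleigh speed and the shear speed. The reversed response of a half-plane to steady loads moving at such speeds is classical (see \cite{CH,CrR}). We need it for a growing load.

Let $0\le b\in C_c^\infty(-1,1)$ have integral $1$. For fixed $\gamma>0$, we have $k^{-4}\mathcal D(\gamma-ick,k)\to\mathcal D_0$ as $|k|\to\infty$. We may thus superpose the above modes with $\sigma=\gamma-ick$. This yields a smooth solution, bounded together with each derivative by $Ce^{\gamma T}$, with normal traction and
\begin{equation}\label{load}
\text{pressure }\ e^{\gamma T}b(X_1-cT),\qquad\text{gap }\ e^{\gamma T}v_\gamma(X_1-cT),
\end{equation}
where
$$v_\gamma(X)=\frac1{2\pi}\int\mathcal R(\gamma-ick,k)\,\hat b(k)\,e^{ikX}dk .$$

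\begin{lemma}\label{rev}
If $\gamma>0$ is small enough, then $v_\gamma\le-1$ on $[-2,2]$.
\end{lemma}

\begin{proof}
The symbol $\mathcal R$ is homogeneous of degree $-1$, so $|\mathcal R(\gamma-ick,k)|\le C/\gamma$ for $|k|\le\gamma$. The functions $\eps\mapsto\mathcal R(\eps\mp ic,\pm1)$ are smooth on $[0,1]$. Their value at $0$ is $-c_1$, where $c_1=c^2\sqrt{1-\varkappa c^2}/\mathcal D_0>0$. Hence
$$\mathcal R(\gamma-ick,k)=-\frac{c_1}{|k|}+O\Big(\frac\gamma{k^2}\Big)\qquad\text{for }|k|\ge\gamma .$$
For $|X|\le2$ we have $\hat b(k)e^{ikX}=1+O(|k|)$, and $\hat b$ decreases rapidly. Therefore $v_\gamma(X)=-\frac{c_1}\pi\log(1/\gamma)+O(1)$.
\end{proof}

\subsection{End of the proof}

Fix $\gamma$ as in Lemma \ref{rev}. Let $r(x)$ be the geodesic distance in $\p\Omega$ to a fixed boundary point. For small $t>0$, we apply on an expanding ring the pressure
$$p(t,x)=e^{-\gamma/t}\,b\Big(\frac{r(x)-ct}{t^2}\Big),$$
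and we set $p=0$ for $t\le0$. On the support, $r$ is comparable to $t$. Thus $p$ is smooth and
\begin{equation}\label{pder}
|\p^\alpha p|\le C_\alpha t^{-2|\alpha|}e^{-\gamma/t}.
\end{equation}
Let $w$ be the smooth solution of the unforced elastic system with $\Sigma(w)\nu=-p\nu$ and $w=0$ for $t\le0$. It has compact support for bounded times. We claim that, for small $t>0$,
\begin{equation}\label{claim}
-w\cdot\nu<0\qquad\text{where }|r(x)-ct|\le2t^2 .
\end{equation}

Suppose that \eqref{claim} fails at points $(t_j,x_j)$ with $t_j\to0$. We may assume that $(r(x_j)-ct_j)/t_j^2\to X_*\in[-2,2]$. Put $\theta_j=t_j^2$ and, for $T\le0$,
$$W_j(T,\mathbf X)=\theta_j^{-1}e^{\gamma/t_j}\,w(t_j+\theta_jT,\ x_j+\theta_j\mathbf X).$$
We use orthonormal axes in which the first direction is $\nabla r(x_j)$ and the last is $-\nu(x_j)$. The rescaled domains are uniformly smooth, and converge locally to the half-space.

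The pressure of $W_j$ is $p_j=e^{\gamma/t_j}p$. For $0<t\le t_j\le1$, we have $1/t-1/t_j\ge\max(|T|,\ t_j/t-1)$. So \eqref{pder} gives, in the rescaled variables,
$$|\p^\alpha p_j|\le C_\alpha(t_j/t)^{2|\alpha|}e^{-\gamma(1/t-1/t_j)}\le C'_\alpha e^{\gamma T/2}.$$
Moreover, $p_j\to e^{\gamma T}b(X_*+X_1-cT)$ locally uniformly.

We now bound $W_j$. Subtract from it a lifting of the traction that vanishes for $t\le0$ and whose derivatives are $O(e^{\gamma T/2})$. The difference $\tilde W$ is traction-free, and solves the system with a source whose derivatives are $O(e^{\gamma T/2})$. For any center $\mathbf X_0$ and $\eta>0$, the energy
$$\mathcal E(T)=\int e^{-\eta\est{\mathbf X-\mathbf X_0}}\big(|\p_T\tilde W|^2+\Sigma(\tilde W):e(\tilde W)\big)\,d\mathbf X$$
satisfies
\begin{equation}\label{gron}
\mathcal E'\le C\eta\,\mathcal E+C_\eta\, e^{\gamma T/2}\mathcal E^{1/2}.
\end{equation}
Choosing $\eta$ with $C\eta<\gamma$, we get $\mathcal E\le Ce^{\gamma T}$. The same argument applies to each $\p_T^k\tilde W$, and $\tilde W$ itself is bounded by integrating in time. Local elliptic regularity for the traction problem then gives
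\begin{equation}\label{unif}
|\p^\alpha W_j|\le C_\alpha e^{\gamma T/2}\qquad\text{for }T\le0,
\end{equation}
uniformly in $j$ and $\mathbf X$.

A subsequence of $W_j$ converges, with all its derivatives, to a solution in the half-space that satisfies \eqref{unif}. Its traction is normal, with pressure $e^{\gamma T}b(X_*+X_1-cT)$. Such a solution is unique. Indeed, the weighted energy of a difference satisfies $\mathcal E'\le C\eta\,\mathcal E$ and $\mathcal E=O(e^{\gamma T})$, so it vanishes; the difference is then independent of $T$, hence zero by \eqref{unif}. The limit is thus a translate of the solution \eqref{load}. The gap of $W_j$ at the origin tends to $v_\gamma(X_*)\le-1$, which is a contradiction. This proves \eqref{claim}.

Let $\chi_0\in C_c^\infty((-2,2);[0,1])$ equal $1$ on $[-1,1]$. On a short time interval, Proposition \ref{crit} applies with
$$g=p,\qquad h=-w\cdot\nu,\qquad\chi=\chi_0\big((r-ct)/t^2\big).$$
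As $p$ is not identically zero, the two solutions are distinct. A translation in time gives the result for any $t_f$.\qed

\section{Comments and further applications}

\paragraph{Other geometric cases.} Both counterexamples are local. By finite speed of propagation, the force and the two solutions can be supported in an arbitrarily small neighborhood of one boundary point. This point is arbitrary for elasticity. In the scalar case it is any point where the boundary curves towards $\Omega$ in some direction. The conditions imposed elsewhere, such as clamping, play no role. In particular, Theorem \ref{T2} holds in a half-space, so the uniqueness theorem of \cite{LS} has no analogue for the elastic system when $n\ge2$.

\paragraph{Moving obstacles.} In Section 4, the solution $u$ given by Proposition \ref{crit} is traction-free and has gap $m$. Subtracting it, we see that $0$ and $w$ both solve the unforced contact problem with the smooth moving constraint $-u\cdot\nu\ge-m$. A body at rest may therefore stay at rest or start to move, under the same motion of the obstacle.

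\paragraph{Remaining questions.} Our forces are smooth and vanish to infinite order at the branching time. We do not decide whether uniqueness can fail when $f=0$ and the obstacle is fixed, or when the data are analytic. For systems with finitely many degrees of freedom, analyticity restores uniqueness (see \cite{Bal}). We also do not address the existence of solutions of \eqref{E} for general data.

\appendix

\section{Properties of the Airy quotient}

\begin{lemma}\label{airy}
Estimate \eqref{Lbound} holds. Moreover, for every $L$ there is a zero $-a$ of $\Ai$ such that $-a\ell^{2/3}$ is not a zero of $\Ai$ for any integer $2\le\ell\le L$.
\end{lemma}

\begin{proof}
The zeros of $\Ai$ are real, and $\Im\omega=2\xi\gamma\ne0$. So \eqref{ode} has a decaying solution with $W(0)=1$. In this proof the norms are those of $L^2(0,\infty)$. Multiplying \eqref{ode} by $\bar W$ gives $\Lambda=\|W'\|^2+\int(\xi^2Y+\omega)|W|^2dY$, whence
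$$\|W\|^2\le\frac{|\Lambda|}{|\Im\omega|},\qquad\|W'\|^2\le|\Lambda|+|\omega|\,\|W\|^2\le\frac{2|\omega|\,|\Lambda|}{|\Im\omega|}.$$
Multiplying \eqref{ode} by $2\bar W'$ and taking real parts gives
$$|\Lambda|^2\le\xi^2\|W\|^2+|\omega|+2|\Im\omega|\,\|W\|\,\|W'\|\le\Big(\frac{|\xi|}{2\gamma}+2\sqrt2\,|\omega|^{1/2}\Big)|\Lambda|+|\omega| .$$
This implies \eqref{Lbound}.

Let $-a_k$ be the $k$-th zero of $\Ai$, and $\mathsf t_k=\frac{3\pi}8(4k-1)$. By \cite[10.4.94 and 10.4.105]{AS},
$$a_k^{3/2}=\mathsf t_k+\tfrac5{32}\mathsf t_k^{-1}+O(k^{-3}).$$
Fix $\ell\ge2$, and suppose that for infinitely many $k$ there is $k'$ with $a_{k'}^{3/2}=\ell a_k^{3/2}$. Then
$$\mathsf t_{k'}-\ell\,\mathsf t_k=\tfrac5{32}(\ell-\ell^{-1})\,\mathsf t_k^{-1}\,(1+o(1)).$$
The right-hand side is non-zero and tends to $0$, while the left-hand side lies in $\frac{3\pi}8\mathbb Z$. This is impossible. Hence $a=a_k$ has the required property for all large $k$.
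\end{proof}

\section{Estimates for the rescaled waves}

We prove Lemma \ref{resc}. We write $\theta=\theta_j$ and $\mathbf X=(X,Y)$. Note that $s_j:=t_j-\rho_j=O(1/j)$. By \eqref{lap}, for $|\mathbf X|\le j$, the coefficients of $L_j-L_\infty$ and their derivatives of any fixed order are
\begin{equation}\label{coef}
O\big(j^{-1}\est{\mathbf X}^2\big).
\end{equation}
The second-order part of $L_j-L_\infty$ involves only $\p_T,\p_U,\p_Z$. Below, $R\ge2$ is at most a fixed power of $\log j$, and $R^C$ denotes a fixed power of $R$, possibly multiplied by a constant.

\paragraph{A time function.} Let $x_j=x^0(s_j)$, let $e_j$ be the unit tangent to the geodesic there, and let $\Pi$ be the orthogonal projection onto $e_j^\perp$. On $\R\times\Omega$ we define
$$S=\theta^{-1}(t-t_j)+\theta^{-3}\big(t-t_j-(x-x_j)\cdot e_j\big).$$
Then $\theta^4\big((\p_tS)^2-|\nabla S|^2\big)=2+\theta^2$, so $S$ has a timelike gradient. In the chart, $S=T+U+\theta^{-3}\beta$ with $\beta=(s-s_j)-(x-x_j)\cdot e_j$. Taylor's formula gives
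\begin{align}
|\beta|&\le C\big(|s-s_j|^3+|s-s_j|(y+|z|)+y^2+|z|^2\big),\label{beta}\\
y+|z|&\le C\big(|\Pi(x-x_j)|+|s-s_j|^2\big).\label{yz}
\end{align}
In particular, $S$ and $\nabla_{\mathbf X}S$ are $O(\est{\mathbf X}^3)$ for $|\mathbf X|\le j$.

By finite speed of propagation, each $(t,x)\in\supp w_j$ satisfies $|x-x'|\le t-t'$ for some $(t',x')\in\supp g_j$. The numbers
$$A_1=\theta^{-1}(t-t'),\qquad A_2=\theta^{-3}\big(t-t'-(x-x')\cdot e_j\big)$$
are non-negative, $A_1+A_2=S+O(1)$, and $|\Pi(x-x')|^2\le2\theta^4A_1A_2$. If $S\le R$, it follows that $|T|\le CR$, $|s-s_j|\le C\theta R$ and, by \eqref{yz}, $Y+|Z|\le CR^2$. Then \eqref{beta} gives $|U|\le CR^3$. Thus
\begin{equation}\label{box}
\supp w_j\cap\{S\le R\}\subset\{|\mathbf X|\le CR^3\}.
\end{equation}
The inequality $A_2\ge0$ also shows that
\begin{equation}\label{left}
U+\theta^{-3}\beta\ge-C\qquad\text{on }\supp W_j .
\end{equation}

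\paragraph{Polynomial bounds.} Let $\mathsf g$ be the Lorentzian form on covectors defined by the principal part of $L_j$, and let $K=\p_T+\p_U$. The limiting metric is $Y\,dT^2+2\,dT\,dU-dY^2-dZ^2$, and it gives $K$ the squared length $Y+2$. By \eqref{coef}, in the box \eqref{box}, $K$ and the gradient of $S$ are future timelike vectors of length at least $1$. Their components, and the coefficients of $\mathsf g$ and of its inverse, are bounded by $R^C$. Hence $KS\ge1$ and
$$\mathsf e(W):=KW\,\mathsf g(dS,dW)-\tfrac12\,KS\,\mathsf g(dW,dW)\ge R^{-C}|\nabla_{\mathbf X}W|^2 .$$

Let $W$ be smooth and vanish on $\{Y=0\}$, with $\supp W\cap\{S\le R\}$ contained in the box. All norms below are taken on $\{S<R,\ Y>0\}$. Multiply $L_jW$ by $(R-S)_+KW$ and integrate by parts. There is no boundary term, since $K$ is tangent to $\{Y=0\}$. As $L_\infty$ is in divergence form and commutes with $K$, \eqref{coef} gives
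$$\int_{S<R}\mathsf e(W)\le R^C\|L_jW\|_{L^2}\|W\|_{H^1}+j^{-1}R^C\|W\|_{H^1}^2 .$$
Also, $\int_{S<R}KS\,W^2=\int(R-S)_+K(W^2)$ gives $\|W\|_{L^2}\le R^C\|\nabla_{\mathbf X}W\|_{L^2}$. For large $j$ we conclude that $\|W\|_{H^1}\le R^C\|L_jW\|_{L^2}$.

We apply this to the tangential derivatives of $W$. These derivations commute with $L_\infty$, and their commutators with $L_j$ are controlled by \eqref{coef}. Recovering the normal derivatives from the equation, we obtain for every $k$
$$\|W\|_{H^{k+1}}\le R^{C_k}\big(\|L_jW\|_{H^k}+j^{-1}\|W\|_{H^{k+1}}\big).$$
The last term is absorbed for large $j$. Take $W=W_j-G(X)\psi(Y)$, where $\psi$ is a cut-off function equal to $1$ near $0$, and use the Sobolev embedding with $R=C\est{\mathbf X}^3$. For each $\alpha$ and all large $j$, we get
\begin{equation}\label{poly}
|\p^\alpha W_j(\mathbf X)|\le C_\alpha\est{\mathbf X}^{N_\alpha}\qquad\text{for }|\mathbf X|\le(\log j)^2 .
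\end{equation}
This proves the first assertion of the lemma.

\paragraph{Identification of the limit.} By \eqref{poly}, every subsequence of $(W_j)$ has a further subsequence converging locally, with all derivatives, to some $W_\infty$. The limit solves $L_\infty W_\infty=0$, equals $G$ on $\{Y=0\}$, and vanishes for $T\le0$. By \eqref{left} and \eqref{beta}, it vanishes for $U\le-C\est{(T,Z,Y)}^3$.

In the original variables, $w_j-G\psi$ solves the homogeneous Dirichlet problem with a source of size $O(\theta^{-4})$. This source acts for a time $O(\theta)$ on a set of volume $O(\theta^{2n+1})$. The energy inequality gives $\|\nabla w_j(t)\|_{L^2(\Omega)}\le C\theta^{-3}\theta^{n+1/2}$ for all $t$. Since $\p_s=-\theta^{-3}\p_U$, Fatou's lemma yields
$$\sup_T\|\p_UW_\infty(T)\|_{L^2(dU\,dZ\,dY)}<\infty .$$
Thus $e^{-T}\p_UW_\infty$ is square integrable on $\{Y>0\}$. By the equation, it is also $C^1$ in $Y\ge0$ with values in $H^{-2}(\R^n)$. For almost every frequency, the Fourier--Laplace transform of $\p_UW_\infty$ is therefore an $L^2$ solution of \eqref{ode}, whose value at $Y=0$ is the transform of $\p_UG$. Hence
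$$\p_U\big(\p_YW_\infty(\cdot,0)+\Lambda G\big)=0 .$$
Both terms in the bracket tend to $0$ as $U\to-\infty$, the second by the Riemann--Lebesgue lemma. So $-\p_YW_\infty(\cdot,0)=\Lambda G$. This limit does not depend on the subsequence, and the lemma is proved.\qed

\end{document}
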